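\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\aS}{{\sf S}}
\newcommand{\eps}{\varepsilon}

\title{A valuative criterion for symplectic affine closures}
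\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth symplectic variety whose regular functions generate its function field. We prove that $\C[U]$ is finitely generated with symplectic singularities if and only if it has no non-trivial non-negative valuation satisfying $v(\{f,g\})\geq v(f)+v(g)$. No group action or grading is assumed.

For $U=T^*X$, the criterion says that no non-trivial valuation of $X$ is preserved by all global differential operators. As an application, we answer a question of Fu and Liu: if $X$ is the punctured cone over a projective manifold $Z$, then $\overline{T^*X}$ is symplectic if and only if $\bP T_Z$ is of Fano type, if and only if the canonical extension of $Z$ is quasi-affine.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. Varieties are quasi-projective, and valuations are real-valued and trivial on $\C$. The affine closure of a smooth variety $U$ is $\overline U=\Spec\C[U]$. We say that $U$ has \emph{birational affinization} if $\C[U]$ generates the field $\C(U)$. If such a $U$ carries a symplectic form, the phrase \emph{$\overline U$ is symplectic} means that $\C[U]$ is finitely generated and that the form is symplectic on $\overline U_{\rm reg}$ and regular on a resolution of $\overline U$, as in \cite{Bea}.

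\subsection{Cotangent bundles}

For a smooth variety $X$, let $S(X)=\C[T^*X]=\bigoplus_kH^0(X,\aS^kT_X)$, and let $D(X)$ be the ring of global differential operators. The variety $T^*X$ has birational affinization when $X$ is quasi-affine, or projective with big tangent bundle.

Fu and Liu asked when $S(X)$ is finitely generated and what its singularities are, and in particular when $\overline{T^*X}$ is symplectic \cite[Question 1.1]{FL26}. It is symplectic for basic affine spaces \cite{Jia,Gan}, for quasi-affine horospherical spaces \cite{FL26}, and for smooth projective equivariant compactifications of reductive groups \cite{Kon}. These proofs rest on the group action. For a projective manifold $Z$, it is shown in \cite[Theorem 1.3]{FL25} that
\begin{equation}\label{e.FL}
\bP T_Z\text{ is of Fano type}\iff
\begin{array}{l}T^*Z\text{ has birational affinization}\\ \text{and }\overline{T^*Z}\text{ is symplectic.}\end{array}
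\end{equation}

Our criterion uses the following notion. For a valuation $v$ of $\C(U)$ and a rational section $\tau$ of $T_U^{\otimes k}$, $k\geq0$, put
\[
v^{\log}(\tau)=\inf_{f_i\in\C(U)^\times}v\bigl(\tau(d\log f_1,\dots,d\log f_k)\bigr).
\]
We call $\tau$ \emph{logarithmic along $v$} if $v^{\log}(\tau)\geq0$. For $k=0$ this means $v(\tau)\geq0$. For $v=\ord_E$, the number $v^{\log}(\tau)$ is the order of $\tau$ as a section of $T(-\log E)^{\otimes k}$.

For example, on the punctured cone over a curve of positive genus, all symmetric tensors are logarithmic along the order of vanishing at the vertex. Our first result says that valuations of this kind are the only obstruction, both to finite generation and to symplectic singularities.

\begin{thm}\label{t.cot}
Let $X$ be a smooth variety such that $T^*X$ has birational affinization. The following are equivalent.
\begin{enumerate}
\item $S(X)$ is finitely generated and $\overline{T^*X}$ is symplectic.
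\item There is no non-trivial valuation of $\C(X)$ along which all global symmetric tensors are logarithmic.
\item There is no non-trivial valuation $w$ of $\C(X)$ such that $w(Pf)\geq w(f)$ for all $P\in D(X)$ and $f\in\C(X)$.
\end{enumerate}
When they hold, $\gr D(X)=S(X)$, so $D(X)$ is finitely generated and Noetherian.
\end{thm}

Even $\C[X]$ is not assumed to be finitely generated. If a connected linear algebraic group acts on a quasi-affine $X$, only invariant valuations need to be tested, since in (3) the subspaces $\{w\geq c\}$ of $\C[X]$ are stable under the Lie algebra. The theorem does not decide finite generation when an obstructing valuation exists.

\begin{cor}\label{c.simple}
Let $X$ be a smooth quasi-affine variety such that $\C[X]$ contains a simple $D(X)$-submodule. Then $\C[X]$, $S(X)$ and $D(X)$ are finitely generated, $D(X)$ is Noetherian, and $\overline{T^*X}$ is symplectic.
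\end{cor}

This applies to the smooth locus of any normal $D$-simple affine variety.

\subsection{Affine cones}

Let $Z\subset\bP^r$ be a projective manifold of positive dimension, with punctured cone $X$. In \cite[Question 1.5]{FL26}, Fu and Liu asked when $\overline{T^*X}$ is symplectic, after proving that it is for equivariantly embedded rational homogeneous spaces. Let
\[
0\longrightarrow\cO_Z\longrightarrow\cE\longrightarrow T_Z\longrightarrow0
\]
be the Atiyah sequence of $\cO_Z(1)$. With Grothendieck's convention for projective bundles, $Z^\natural=\bP\cE\setminus\bP T_Z$ is the \emph{canonical extension} of Greb and Wong \cite{GW}.

\begin{thm}\label{t.cone}
The following are equivalent.
\begin{enumerate}
\item $\overline{T^*X}$ is symplectic.
\item $\bP T_Z$ is of Fano type.
\item $Z^\natural$ is quasi-affine.
\end{enumerate}
In particular, (1) and (3) do not depend on the embedding of $Z$.
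\end{thm}

By \cite{FL25,Kon}, the conditions hold for toric manifolds, the quintic del Pezzo threefold and smooth group compactifications. It was known that $T_Z$ is big if $Z^\natural$ is affine \cite{GW}, or if the section ring of $\cO_Z(1)$ is $D$-simple \cite{Hsi}. Both hypotheses now imply that $\bP T_Z$ is of Fano type.

\subsection{Symplectic forms and volume forms}

The results above come from a finite generation theorem in which no cotangent bundle appears. Call a valuation $v$ of a Poisson field \emph{Poisson} if $v(\{f,g\})\geq v(f)+v(g)$ for all $f,g$, that is, if the Poisson tensor is logarithmic along $v$. This is the weight zero case of the notion in \cite{HTWZ}.

\begin{thm}\label{t.main}
Let $U$ be a smooth variety with birational affinization.
\begin{enumerate}
\item Suppose that $U$ has a nowhere vanishing top form $\Omega$. Then exactly one of the following holds.
\begin{enumerate}
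\item $\C[U]$ is finitely generated, $\Omega$ generates the canonical sheaf of $\overline U$, and $\overline U$ has canonical singularities.
\item There is a non-trivial valuation along which all global sections of $T_U^{\otimes k}$, for all $k\geq0$, are logarithmic.
\end{enumerate}
\item Suppose that $U$ is symplectic. Then $\overline U$ is symplectic if and only if no non-trivial Poisson valuation is non-negative on $\C[U]$.
\end{enumerate}
\end{thm}

The main difficulty is that there is no finitely generated model to start from. We overcome it with Theorem \ref{t.est}, which bounds the poles of a tensor field in terms of an asymptotic base locus. It is a local counterpart of the generic semipositivity theorems of Miyaoka and Campana--P\u aun \cite{CP}. Its proof combines the Bochner method of Enoki and Guenancia \cite{Gue} with auxiliary Monge--Amp\`ere equations, in the manner of Guo, Phong and Sturm \cite{GPS}. To pass from differential operators to symmetric tensors, we take norms in characteristic $p$.

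\section{Preliminaries}

\subsection{Valuations}

A divisorial valuation is a positive multiple of some $\ord_E$. We write $A_W(v)$ for its log discrepancy over a smooth projective variety $W$. For each effective divisor $D$ on $W$, positivity of the log canonical threshold gives a constant $C_D$ with
\begin{equation}\label{e.lct}
v(D)\leq C_D\,A_W(v).
\end{equation}

\begin{lem}\label{l.centre}
Let $\Omega\neq0$ be a rational top form on a variety $Y$ which is regular on a resolution. Then $\Omega^{-1}$ is not logarithmic along any non-trivial valuation with a centre on $Y$. In particular, no non-trivial Poisson valuation has a centre on a symplectic variety.
\end{lem}

\begin{proof}
Near the centre of $v$ on the resolution, choose \'etale coordinates $z_1,\dots,z_d$ with $v(z_1)>0$. Write $\Omega=u\,dz_1\wedge\dots\wedge dz_d$ with $u$ regular. The value of $\Omega^{-1}$ on the forms $d\log z_i$ is a non-zero constant times $(uz_1\cdots z_d)^{-1}$, which has negative valuation. If a Poisson tensor is logarithmic, so is its top exterior power; this gives the second statement.
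\end{proof}

Let $w$ be a valuation of $K=\C(X)$. For a sum $Q=\sum Q_k$ of rational symmetric tensors, with $Q_k$ of degree $k$, put $\tilde w(Q)=\min_kw^{\log}(Q_k)$. Suppose that $w=\ord_E$, and let $t,x_2,\dots,x_n$ be local coordinates with $E=\{t=0\}$ and dual fibre coordinates $\xi_i$. Then $\tilde w$ is the Gauss extension of $w$ for the variables $t\xi_1,\xi_2,\dots,\xi_n$.

\begin{lem}\label{l.gauss}
Suppose that $T^*X$ has birational affinization and $\tilde w\geq0$ on $S(X)$. Then $\tilde w|_{S(X)}$ defines a Poisson valuation of $\C(T^*X)$ extending $w$.
\end{lem}

\begin{proof}
Finitely many forms $d\log f$ which span $\Omega_K^1$ generate a free module over the valuation ring of $w$. A basis of it defines a Gauss extension of $w$. These extensions form a decreasing net, whose limit on $S(X)$ is $\tilde w$. The limit is finite on non-zero elements, so it is a valuation extending $w$.

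For homogeneous $P,Q$, the function $\{P,Q\}(df_1,\dots,df_l)$ is a linear combination of terms $P\bigl(d(Q(df_{i_1},\dots)),df_{j_1},\dots\bigr)$ and of the same terms with $P,Q$ exchanged. Each has valuation at least $\tilde w(P)+\tilde w(Q)+\sum w(f_i)$. The Poisson inequality follows on $S(X)$, and passes to fractions by the Leibniz rule.
\end{proof}

\subsection{Big divisors}

Let $L$ be a big $\Q$-divisor on a smooth projective $d$-fold $W$. For a prime divisor $E$, put $\sigma_E(L)=\inf\{\ord_ED:0\leq D\sim_\Q L\}$.

A \emph{Fujita sequence} consists of smooth models $\pi_j\colon W_j\to W$ and decompositions $\pi_j^*L\sim_\Q H_j+F_j$ with $H_j$ nef, $F_j\geq0$ and $H_j^d\to\vol(L)$. The volume is differentiable at $L$, and for $|t|\leq1$,
\[
\vol(H_j+t\pi_j^*D)\geq H_j^d+d\,t\,\pi_j^*D\cdot H_j^{d-1}-Ct^2,
\]
with $C$ depending only on $L$ and $D$ \cite[Theorem A and Corollary 3.4]{BFJ}. Hence every Fujita sequence satisfies
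\begin{equation}\label{e.der}
\pi_j^*D\cdot H_j^{d-1}\longrightarrow\frac1d\,\frac{d}{dt}\Big|_{t=0}\vol(L+tD).
\end{equation}
Taking $D=L$ gives $F_j\cdot H_j^{d-1}\to0$.

The next statement was conjectured by C.~Li and proved by Trusiani \cite[Theorem B]{Tru}. We include a short proof of the form that we need.

\begin{lem}\label{l.fujita}
There is a Fujita sequence with $K_{W_j/W}\cdot H_j^{d-1}\to0$.
\end{lem}

\begin{proof}
For a large integer $s$, choose a Fujita approximation of $L$ on a smooth model $W_1$ whose nef part $M$ satisfies $M^d\geq\vol(L)-s^{-2}$. Then
\[
s^d\vol(L)-O(s^{d-1})\leq\vol(K_{W_1}+sM)\leq\vol(K_W+sL).
\]
The divisor $sM$ is $\Q$-linearly equivalent to a big klt boundary. By \cite[Theorem 1.2]{BCHM}, $K_{W_1}+sM$ has a log terminal model $W_2$. On a common resolution $\pi\colon W'\to W$ we have
\[
K_{W'}+sM\sim_\Q Q+R,
\]
where $Q$ is nef and pulled back from $W_2$, and $R\geq0$ is exceptional over $W_2$. Thus $Q^d=\vol(K_{W_1}+sM)$ and $R\cdot Q^{d-1}=0$.

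Fix $c$ such that $cL-K_W$ is $\Q$-linearly equivalent to an effective divisor. The negativity lemma gives $Q\leq\pi^*\pi_*Q$, so the same holds for $(s+c)\pi^*L-Q$. Therefore the divisors $H=Q/(s+c)$ form a Fujita sequence as $s\to\infty$. By the Khovanskii--Teissier inequality,
\begin{align*}
K_{W'}\cdot H^{d-1}&=(Q-sM)\cdot H^{d-1}\\
&\leq(H^d)^{\frac{d-1}d}\Bigl(\vol(K_W+sL)^{1/d}-s(M^d)^{1/d}\Bigr).
\end{align*}
By \eqref{e.der}, the last expression has the same limit as $\pi^*K_W\cdot H^{d-1}$.
\end{proof}

We may replace each $W_j$ by any higher smooth model. By Kodaira's lemma, we may then perturb $H_j$ to be ample.

\subsection{Monge--Amp\`ere equations}

We normalize $dd^c$ so that $dd^c\log|z|^2=[z=0]$. On a compact K\"ahler $d$-fold with K\"ahler form $\omega$ of volume $V$, consider the equation $(\omega+dd^c\psi)^d=V\nu$ for a probability measure $\nu$. We use three facts.
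\begin{enumerate}[label=(M\arabic*)]
\item If $\nu$ is smooth and positive, there is a smooth solution with $\omega+dd^c\psi>0$ \cite{Yau}.
\item Suppose that a probability measure $\mu$ satisfies $\int e^{-\alpha u}d\mu\leq C$ for all $\omega$-psh $u$ with $\sup u=0$. If $\nu=f\mu$ with $\|f\|_{L^2(\mu)}\leq2$, the oscillation of the $\omega$-psh solution is bounded in terms of $d,\alpha,C$ only \cite[Theorem A]{DGG}.
\item For fixed $\omega$ and densities in a bounded subset of $L^p$, $p>1$, the solution modulo constants is a uniformly continuous function of the density, from $L^1$ to $L^\infty$ \cite[\S\,4]{Kol}.
\end{enumerate}

\section{Tensor fields and base loci}

In this section we prove the estimate on which the paper rests. We write $\Delta^+$ for the positive part of a divisor $\Delta$.

\begin{thm}\label{t.est}
Let $\Delta,N,G$ be $\Q$-divisors on a smooth projective $d$-fold $W$, and let $k\geq0$. Assume that
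\begin{itemize}
\item $\Delta$ has simple normal crossing support and coefficients $<1$;
\item $N\sim_\Q-(K_W+\Delta)$ is semiample;
\item $L=G+kN$ is big, and $\vol(L+\Delta^+)=\vol(L)$.
\end{itemize}
Let $\tau\neq0$ be a rational section of $T_W^{\otimes k}$ with $\dv\tau+G\geq0$. Then every prime divisor $E\subset W$ satisfies
\[
\sigma_E(L)\leq k(1-\ord_E\Delta)+\ord_EG+\ord_E^{\log}(\tau).
\]
\end{thm}

\begin{proof}
Put $\sigma=\sigma_E(L)$, $a=1-\ord_E\Delta$ and $b=\ord_EG+\ord_E^{\log}(\tau)$. Fix a K\"ahler form $\omega_0$ on $W$ and a smooth semipositive form $\beta\in c_1(N)$. Let $\mu$ be the probability measure with $\Ric(\mu)=\beta+[\Delta]$; its density is in $L^p$ for some $p>1$. Choose a smooth form $\theta_G$ and a function $\gamma$ with $dd^c\gamma=[G]-\theta_G$, and put $\theta=\theta_G+k\beta\in c_1(L)$. By compactness and Skoda's uniform integrability theorem, there are $\alpha,C>0$ such that
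\begin{equation}\label{e.skoda}
\int e^{-\alpha u}d\mu\leq C,\qquad\int|u|\,\omega_0^d\leq C
\end{equation}
for every $\theta$-psh function $u$ with $\sup u=0$.

We construct a metric for each small $\eps>0$. The positive constants $c,C,C_0$ below are independent of $\eps$. Pull-backs of forms, functions and measures are left implicit.

\smallskip\noindent\emph{Step 1: the metric.}
By Lemma \ref{l.fujita} and \eqref{e.der}, there are $\pi\colon W'\to W$ and $\pi^*L\sim_\Q H+F$, with $H$ ample and $F\geq0$, such that
\begin{equation}\label{e.small}
V:=H^d\geq\tfrac12\vol(L),\qquad(F+K_{W'/W}+\pi^*\Delta^+)\cdot H^{d-1}\leq\eps.
\end{equation}
We may assume that $\Delta'=\pi^*\Delta-K_{W'/W}=\sum c_iD_i$ has simple normal crossing support. We have $c_i<1$ and $\Delta'^+\leq\pi^*\Delta^+$.

We first find a K\"ahler form $\omega\in c_1(H)$ to which (M2) applies with uniform constants. Start with any K\"ahler form $\omega_1\in c_1(H)$ and write $\omega_1+[F]=\theta+dd^cu_1$. Let $\Phi$ be the regularized upper envelope of the $\omega_1$-psh functions $\psi$ with $u_1+\psi\leq0$. It is a decreasing limit of smooth strictly $\omega_1$-psh functions \cite{BlK}. By Dini's lemma one of these, $\Phi_1$, satisfies $u_1+\Phi_1\leq1$. Put $\omega=\omega_1+dd^c\Phi_1$.

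If $\psi$ is $\omega$-psh with $\sup\psi=0$, then $u=u_1+\Phi_1+\psi$ descends to a $\theta$-psh function on $W$. By definition of the envelope, $\Phi_1+\psi-\sup u\leq\Phi\leq\Phi_1$, so $\sup u\geq0$. Hence $\psi\geq u-\sup u-1$, and \eqref{e.skoda} gives $\int e^{-\alpha\psi}d\mu\leq e^\alpha C$.

Write $\mu=\prod|s_i|^{-2c_i}dV'$ on $W'$, where $s_i$ defines $D_i$ and $dV'$ is a smooth volume form. Let $\mu_t$ be the probability measure proportional to $\prod(|s_i|^2+t)^{-c_i}dV'$. For $t>0$ small in terms of $\eps$, dominated convergence, (M2) and (M3) give:
\begin{enumerate}[label=(\roman*)]
\item $\|\mu_t-\mu\|\leq\eps$ in total variation;
\item if $0<f\leq1/\eps$ is smooth, $\int f\,d\mu_t=1$ and $\int f^2d\mu_t\leq2$, then the solution of $(\omega+dd^c\psi)^d=Vf\mu_t$ has oscillation at most $C_0/2$.
\end{enumerate}
Let $g\in c_1(H)$ be the K\"ahler form with $g^d=V\mu_t$. If $\Theta_i$ is the curvature of the metric on $\cO(D_i)$, then
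\[
\Ric(g)=\beta+\sum c_i\Theta_{i,t},\qquad
\Theta_{i,t}:=\Theta_i+dd^c\log(|s_i|^2+t)\geq\frac{t}{|s_i|^2+t}\Theta_i.
\]
Put $\chi_t=\sum t/(|s_i|^2+t)$ and $\kappa=\sum_{c_i>0}c_i\Theta_{i,t}+C_\eps\chi_t\omega$. For a suitable $C_\eps$ independent of $t$, we have $\kappa\geq0$ and $\Ric(g)\leq\beta+\kappa$.

By (ii) and the Chern--Levine--Nirenberg inequality, $\int\bigl|\log|s_i|^2\bigr|\,\omega\wedge g^{d-1}$ is bounded as $t\to0$. Hence $\int\chi_t\,\omega\wedge g^{d-1}\to0$. By \eqref{e.small}, we can fix $t$ so that also $\int\kappa\wedge g^{d-1}\leq2\eps$.

\smallskip\noindent\emph{Step 2: a differential inequality.}
Write $g+[F]=\theta+dd^cu$ with $\sup u=0$, and put
\[
\Psi=\log|\tau|_g^2+\gamma-u.
\]
Cramer's rule shows that on $W'$ the poles of $\tau$ are bounded by $\pi^*G+kK_{W'/W}$. The mean curvature of $(T_{W'}^{\otimes k},g)$ is induced by the Ricci endomorphism, so its eigenvalues are at most $k\tr_g(\beta+\kappa)$. The Bochner and Poincar\'e--Lelong formulas give
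\[
dd^c\Psi\wedge g^{d-1}\geq-\bigl(g+k\kappa+[F]+k[K_{W'/W}]\bigr)\wedge g^{d-1}
\]
as measures. Let $\square=dd^c(\cdot)\wedge g^{d-1}/g^d$. Applying the heat operator of $\square$ for a short time, we obtain smooth functions $\Psi'$ and $\nu\geq0$ with
\begin{equation}\label{e.lap}
\square\Psi'\geq-1-\nu,\qquad\int\nu\,d\mu_t\leq C\eps,\qquad\mu_t\{|\Psi'-\Psi|>1\}\leq\eps.
\end{equation}
Define
\[
m_\eps(s)=\mu_t\{\Psi'\geq s\},\qquad m(s)=\limsup_{\eps\to0}m_\eps(s).
\]

\smallskip\noindent\emph{Step 3: $m$ decays faster than any exponential.}
Almost everywhere on $W$ we have $\Psi\leq C+k\log\tr_{\omega_0}g-u$, and $\int(\tr_{\omega_0}g)\,\omega_0^d\leq d\,L\cdot\omega_0^{d-1}$. Thus $\int\Psi^+\omega_0^d\leq C$. Since $\mu$ is absolutely continuous, (i) and \eqref{e.lap} show that $m(s)\to0$ as $s\to\infty$.

Fix $\Lambda\geq1$, and let $s$ satisfy $m(s)<\frac18(\Lambda+1)^{-2d}$. For small $\eps$, a cut-off gives a function $f$ as in (ii) with $f\geq(\Lambda+1)^d$ on $\{\Psi'\geq s\}$. Solve $(g+dd^c\phi)^d=fg^d$ with $\sup\phi=0$. Applying (ii) to $f$ and to $1$ gives $\phi\geq-C_0$. By the arithmetic-geometric mean inequality, $\square\phi\geq\Lambda$ on $\{\Psi'\geq s\}$.

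Let $\chi$ be smooth and convex, zero on $(-\infty,s]$, with $0\leq\chi'\leq1$ and $\chi(s+2)\geq1$. By \eqref{e.lap},
\[
\Lambda\,m_\eps(s+2)\leq\int\chi(\Psi')\,\square\phi\,d\mu_t=\int\phi\,\square\chi(\Psi')\,d\mu_t\leq C_0\bigl(m_\eps(s)+C\eps\bigr).
\]
Thus $m(s+2)\leq(C_0/\Lambda)m(s)$ for all large $s$. As $\Lambda$ is arbitrary, $m(s)=O(e^{-Rs})$ for every $R>0$.

\smallskip\noindent\emph{Step 4: a lower bound near $E$.}
Fix a small polydisc in $W$ around a general point of $E=\{z_1=0\}$. Put $\eta_1=dz_1/z_1$ and $\eta_i=dz_i$ for $i>1$. On this polydisc, the density of $\mu$ is comparable to $|z_1|^{2a-2}$. For suitable indices, $|\tau(\eta_{i_1},\dots,\eta_{i_k})|^2e^\gamma$ is comparable to $|z_1|^{2b}$.

Since $H$ is ample, $\ord_EF\geq\sigma$. Thus $u-\sigma\log|s_E|^2$ is $C\omega_0$-psh with bounded $L^1$-norm, so it is bounded above by $C$. Setting $T=\sum|\eta_i|_g^2$, we get
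\begin{equation}\label{e.low}
\Psi\geq(b-\sigma)\log|z_1|^2-k\log T-C.
\end{equation}

Let $\mathbb D_r$ be the part of the polydisc where $r\leq|z_1|^2\leq2r$. For $C$ large and all small $r$, the form $\omega_r=C\omega_0+dd^c\log(|s_E|^2+r)$ is K\"ahler on $W$ and dominates $c\sum\sqrt{-1}\,\eta_i\wedge\bar\eta_i$ on $\mathbb D_r$. Its class is independent of $r$. Since $L$ is big,
\[
\int_{\mathbb D_r}T\,d\mu_t\leq C\int\omega_r\wedge g^{d-1}\leq C\,\pi^*L\cdot H^{d-1}\leq C.
\]
We have $\mu(\mathbb D_r)\geq cr^a$. By Chebyshev's inequality, $T\leq Cr^{-a}$ on a subset of $\mathbb D_r$ of $\mu_t$-measure at least $cr^a-\eps$. Now \eqref{e.low} gives
\[
m\bigl((\sigma-b-ka)\log(1/r)-C\bigr)\geq cr^a
\]
for all small $r$. By Step 3 this forces $\sigma\leq b+ka$.
\end{proof}

\section{Varieties with a volume form}

In this section we prove Theorem \ref{t.main}. Let $U$ and $\Omega$ be as in its first part, and put $S=\C[U]$. Choose a smooth projective compactification $W$ whose boundary $B$ is a simple normal crossing divisor. Then $S$ is the union of the spaces $S_{\leq m}=H^0(W,mB)$, and $B$ is big.

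For $v=c\ord_E$, put $a(v)=c(1+\ord_E\Omega)$. Since $\dv_W\Omega$ is supported on $B$, there is a constant $c_0$ with
\begin{equation}\label{e.c0}
|a(v)-A_W(v)|\leq c_0\,v(B).
\end{equation}
Define
\[
p_m(v)=\tfrac1m\max\{-v(f):0\neq f\in S_{\leq m}\},\qquad p(v)=\sup_mp_m(v).
\]
Then $0\leq p_m(v)\leq v(B)$, and $p_m(v)=0$ exactly when $v\geq0$ on $S_{\leq m}$.

Let $\mathfrak b_m$ be the base ideal of $|mB|$, so that $p_m(v)=v(B)-v(\mathfrak b_m)/m$. By \cite[Theorem 11.2.21]{Laz}, there is an effective divisor $D$ with $\mathcal J(\|mB\|)(-D)\subset\mathfrak b_m$ for all large $m$. Subadditivity gives $\mathfrak b_{lm}\subset\mathcal J(\|mB\|)^l$. With \eqref{e.lct}, we obtain for all large $m$
\begin{equation}\label{e.unif}
p(v)-p_m(v)\leq v(D)/m\leq C_DA_W(v)/m.
\end{equation}

\begin{prop}\label{p.seq}
Either alternative (a) of Theorem \ref{t.main} holds, or there are divisorial valuations $v_j$ with $v_j(B)=1$ and $A_W(v_j)\leq c_0$ such that
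\[
\liminf_{j\to\infty}v_j^{\log}(\tau)\geq0\quad\text{for all }k\geq0\text{ and }\tau\in H^0(U,T_U^{\otimes k}).
\]
\end{prop}

\begin{proof}
The map from $U$ to the spectrum of a suitable finitely generated subalgebra of $S$ is birational, hence an isomorphism over $\{h\neq0\}$ for some $h\neq0$. Choose $\ell$ such that $S_{\leq\ell}$ contains $h$ and generators of this subalgebra. Then
\begin{equation}\label{e.h}
p_\ell(v)=v(h)=0\ \Longrightarrow\ v(B)=0.
\end{equation}
Below, $m$ is a multiple of $\ell$.

\smallskip\noindent\emph{Case 1: for some $m$, every divisorial $v$ with $p_m(v)=0$ has $a(v)>0$.}
Let $M'$ be the normalization of $\Spec\C[S_{\leq m}]$. Embed $U$ in a smooth variety $\widetilde M$, projective over $M'$, with simple normal crossing boundary $\widetilde B$. By assumption, $K_{\widetilde M}=\dv\Omega$ is effective. Hence $\Gamma=2K_{\widetilde M}+\widetilde B$ is effective with support $\widetilde B$.

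By \cite[Theorem 1.2]{BCHM}, applied to the klt pair $(\widetilde M,\frac12\widetilde B)$ over $M'$, the ring $\bigoplus_iH^0(i\Gamma)$ is finitely generated. So is its quotient $S=\bigcup_iH^0(i\Gamma)$. A similar use of \cite{BCHM} appears in \cite{Kon}.

Every prime divisor $D_0$ of the normal variety $\overline U$ is the image of a prime divisor of $U$. Indeed, take a rational function with polar locus $D_0$. Multiply it by a high power of an element of $S$ that vanishes on the images of the contracted divisors of $U$ but not on $D_0$. If $D_0$ did not appear on $U$, the product would lie in $S$, although it has a pole along $D_0$.

Thus $\Omega$ generates the canonical sheaf of $\overline U$. The divisors over $\overline U$ have $a(v)>0$, so its singularities are canonical.

\smallskip\noindent\emph{Case 2: for every $m$, some divisorial $v$ has $p_m(v)=0$ and $a(v)\leq0$.}
Let $j$ be a large integer and choose $m\geq j^2$. Let $\rho\colon W_m\to W$ be a log resolution of $B$, $\dv h$, $\mathfrak b_\ell$ and $\mathfrak b_m$ which extracts such a $v$. For $i=\ell,m$, put
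\[
M_i=\rho^*B-\tfrac1i\operatorname{Fix}|i\rho^*B|.
\]
These divisors are semiample, $0\leq M_i\leq\rho^*B$, and $\ord_EM_i=p_i(E)$.

The divisor $\Gamma=\dv h+2\ell M_\ell$ satisfies $\Gamma\geq\ell M_\ell\geq0$. By \eqref{e.h}, $\Gamma\geq c_1\rho^*B$ for some $c_1>0$. This constant is independent of $j$, because both divisors come from a fixed model. For rational $\delta\geq0$, put
\[
\Delta_\delta=-\dv_{W_m}\Omega-jM_m-\delta\Gamma,\qquad N_\delta=jM_m+2\ell\delta M_\ell.
\]
Then $N_\delta\sim_\Q-(K_{W_m}+\Delta_\delta)$, and for each prime divisor $E\subset W_m$,
\[
1-\ord_E\Delta_\delta=a(E)+jp_m(E)+\delta\ord_E\Gamma.
\]
This number is at least $1$ unless $E$ lies over $B$.

Let $\delta_0\geq0$ be minimal such that all these numbers are non-negative. By \eqref{e.c0}, $\delta_0\leq c_0/c_1$. One of them vanishes at $\delta_0$: this follows from minimality if $\delta_0>0$, and from the choice of $v$ if $\delta_0=0$. Fix the corresponding divisor $E$, and put $v_j=\ord_E/\ord_E(B)$. Then $a(v_j)+jp_m(v_j)\leq0$. By \eqref{e.c0} and \eqref{e.unif},
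\begin{equation}\label{e.vj}
A_W(v_j)\leq c_0,\qquad(p-p_m)(v_j)=O(j^{-2}),\qquad p(v_j)=O(j^{-1}).
\end{equation}

Let $0\neq\tau\in H^0(U,T_U^{\otimes k})$ have poles bounded by $c_\tau B$ on $W$, with $c_\tau>0$. For rational $\delta>\delta_0$, the coefficients of $\Delta_\delta$ are $<1$. Put
\[
c=c_\tau+k(j+2\ell\delta),\qquad L=c\rho^*B+kK_{W_m/W},\qquad G=L-kN_\delta.
\]
Then $G\geq c_\tau\rho^*B+kK_{W_m/W}$, so $\dv\tau+G\geq0$. For sufficiently divisible $i$ we have $H^0(iL)=S_{\leq ic}$, whence $\sigma_E(L)=\ord_EL-c\,p(E)$.

We check the condition on volumes. If a component $B_0$ of $B$ has $p(B_0)>0$, then \eqref{e.unif} shows that its strict transform does not occur in $\Delta_\delta^+$ once $j$ is large. If $p(B_0)=0$, no element of $S$ has a pole along $B_0$. All other components of $\Delta_\delta^+$ are $\rho$-exceptional. Hence $H^0(i(L+\Delta_\delta^+))=H^0(iL)$.

Theorem \ref{t.est} therefore applies and gives
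\[
\ord_E^{\log}(\tau)\geq k\ord_EN_\delta-c\,p(E)-k(1-\ord_E\Delta_\delta).
\]
Letting $\delta$ decrease to $\delta_0$, we find
\[
v_j^{\log}(\tau)\geq-kj\,(p-p_m)(v_j)-(c_\tau+2k\ell\delta_0)\,p(v_j).
\]
The right-hand side tends to zero by \eqref{e.vj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Suppose that (a) fails, and take the $v_j$ of Proposition \ref{p.seq}. By \eqref{e.lct}, the sequence $v_j(f)$ is bounded for each $f\in\C(U)^\times$. Its limit along a fixed non-principal ultrafilter defines a valuation $v$ with $v(B)=1$. All global tensor fields are logarithmic along $v$, so (b) holds.

Conversely, a valuation as in (b) is non-negative on $S$. If (a) also held, it would have a centre on $\overline U$, and Lemma \ref{l.centre} would contradict (b). This proves (1).

For (2), let $\Omega$ be the top power of the symplectic form. If (a) holds, the symplectic form is regular and non-degenerate in codimension one on $\overline U$, and $\overline U$ has rational Gorenstein singularities. It is then symplectic by \cite[Theorem 6]{Nam}. If (b) holds, the valuation is Poisson and non-negative on $S$. Finally, Lemma \ref{l.centre} excludes such a valuation when $\overline U$ is symplectic.
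\end{proof}

\section{Cotangent bundles}

In this section, $X$ is a smooth $n$-fold such that $T^*X$ has birational affinization. We put $K=\C(X)$ and $S=S(X)$, and write $\Omega$ for the Liouville volume form.

\subsection{From operators to tensors}

An operator may lower a valuation even though its symbol is logarithmic. The next lemma shows that some other symmetric tensor then detects this. The descent to characteristic zero is in the spirit of \cite{Mus}.

\begin{lem}\label{l.norm}
Let $0\neq P\in D(X)$. There are non-zero elements $h,y_1,\dots,y_{2n}\in S$ and finite-dimensional subspaces $V_m\subset S$, $m\geq1$, such that
\[
\min_{Q\in V_m}\tilde w(Q)\leq m\bigl(w(Pf)-w(f)\bigr)+\tilde w(h)+\sum_i|\tilde w(y_i)|
\]
for every divisorial valuation $w$ of $K$ and every $f\in K^\times$.
\end{lem}

\begin{proof}
Let $X^c$ be a smooth projective compactification of $X$ whose boundary $B$ is a divisor. Let $W$ be the projective completion of $T^*X^c$, with divisor at infinity $H_\infty$. If $P$ has order $k$ and poles bounded by $cB$, put $G=kH_\infty+cB$ on $W$.

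Choose algebraically independent $y_1,\dots,y_{2n}\in S$, and write $dy=dy_1\wedge\dots\wedge dy_{2n}=h\Omega$. Choose an effective divisor $D$, supported outside $T^*X$, that bounds the poles of the $y_i$ and of $dy$. Put
\[
V_m=\{Q:Q\Omega\in H^0(W,K_W+mG+(2n+1)D)\}.
\]

Fix $m$ and $w=\ord_E$. Let $t,x_2,\dots,x_n$ be coordinates at $E$ on some model, and let $\cO_w$ be the valuation ring. Put
\[
\cD_w=\cO_w\langle t\partial_t,\partial_2,\dots,\partial_n\rangle,
\]
and write $P=t^bP_0$ with $P_0\in\cD_w\setminus t\cD_w$. Then $w(Pf)-w(f)\geq b$.

Spread out these data over a finitely generated ring, and reduce at a general closed point, of characteristic $p$. The $y_i$ remain a separating transcendence basis, and the formation of $V_m$ commutes with reduction. The number $b$ and the values of $\tilde w$ on $h$, the $y_i$ and a basis of $V_m$ are unchanged. It thus suffices to prove the inequality, with $b$ in place of $w(Pf)-w(f)$, in characteristic $p$.

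The sheaf of crystalline differential operators is locally free of rank $q=p^{2n}$ over its centre. The centre is identified with the $p$-th powers in $\cO_{T^*X^c}$ by $\partial_i^p\mapsto\xi_i^p$ \cite[\S\S\,1.3 and 2.1]{BMR}. Let $\Nm$ denote the determinant of left multiplication over the centre, and put $F=\Nm(P)$. For a function $g$ we have $\Nm(g)=g^q$, as one sees by taking $p$-th powers. In the basis $x^\alpha\partial^\beta$ with exponents $<p$, the matrix entries of $P$ have fibre degree at most $k+|\beta|-|\beta'|$. It follows that $F\in H^0(W,qG)$.

We claim that $\tilde w(F)=qb$. The algebra $\cD_w$ is free of rank $q$ over
\[
\mathcal Z=\cO_w^p[t^p\partial_t^p,\partial_2^p,\dots,\partial_n^p],
\]
because $(t\partial_t)^p-t\partial_t=t^p\partial_t^p$. The element $t$ is normal in $\cD_w$, and $\cD_w/t\cD_w$ is a domain. Hence left multiplication by $P_0$ is injective on $\cD_w/t^p\cD_w$, which is free over the domain $\mathcal Z/t^p\mathcal Z$. So $\Nm(P_0)$ lies in $\mathcal Z\setminus t^p\mathcal Z$, that is, $\tilde w(\Nm P_0)=0$. This proves the claim.

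Now write $F^m=\sum c_\alpha^qy^\alpha$, with $0\leq\alpha_i<q$. The $2n$-fold iterated Cartier operator sends $F^m\prod y_i^{q-1-\alpha_i}\,dy$ to $c_\alpha\,dy$. It maps $H^0(K_W+qD')$ to $H^0(K_W+D')$ for every divisor $D'$, so $hc_\alpha\in V_m$. Since $\tilde w(F^m)=qmb$, some $\alpha$ satisfies $\tilde w(c_\alpha)\leq mb+\sum|\tilde w(y_i)|$.
\end{proof}

\subsection{From tensors to operators}

\begin{prop}\label{p.lift}
Suppose that $M=\overline{T^*X}$ is symplectic, and let $\widehat X\to X$ be a $\Gm$-torsor. For each $Q\in H^0(X,\aS^kT_X)$ there is a $\Gm$-invariant differential operator of order at most $k$ on $\widehat X$ whose symbol projects to $Q$. In particular, $\gr D(X)=S$.
\end{prop}

\begin{proof}
Let $\Gm$ act by scaling the fibres of $T^*X$. Embed $T^*X$ equivariantly in a smooth variety projective over $M$, and run a minimal model program over $M$ \cite{BCHM}. Each step is equivariant. It is an isomorphism on $T^*X$, because $\dv\Omega$ is effective and disjoint from $T^*X$.

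The output is crepant over $M$, so it is a terminal symplectic variety. It is Cohen--Macaulay, its structure sheaf has no higher cohomology, and its singular locus has codimension at least four \cite{Nam2}. Its smooth locus $V\supset T^*X$ is therefore symplectic and satisfies
\[
\C[V]=S,\qquad H^1(V,\cO)=H^2(V,\cO)=0.
\]

By \cite{BK} and \cite[\S\S\,2.2--2.3]{Los}, such a $V$ has an even graded quantization. This is a $\Gm$-equivariant quantization $\cQ$ with an equivariant anti-involution that lifts the identity and sends $\hbar$ to $-\hbar$. We give $\hbar$ weight one.

Let $\cL$ be the line bundle of $\widehat X$. For integers $i,j$, the pull-back of $\cL^i\otimes\omega_X^j$ extends to an equivariant line bundle on $V$. Since $H^2(V,\cO)=0$, it lifts to an equivariant locally free $\cQ$-module of rank one. The endomorphism sheaf $\cQ_{ij}$ of this module is again an equivariant quantization. Since $H^1(V,\cO)=0$, the tensor $Q$ lifts to a global section of $\cQ_{ij}$ of weight $k$.

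Restrict an equivariant quantization to $T^*X$ and push it forward to $X$. Its weight spaces, nested by multiplication by $\hbar$, form a filtered sheaf of algebras with graded Poisson algebra $\aS^\bullet T_X$. This is a sheaf of twisted differential operators.

For $\cQ$, the anti-involution induces an anti-automorphism of this sheaf acting by $(-1)^k$ on $\aS^kT_X$. Its $(-1)$-eigenspace in order one lifts each vector field $\xi$ to an operator $l_\xi$, with
\[
[l_\xi,l_\eta]=l_{[\xi,\eta]},\qquad l_{f\xi}=\tfrac12(fl_\xi+l_\xi f).
\]
These are the relations for Lie derivatives of half-densities, so the sheaf is $\cD(\omega_X^{1/2})$. For $\cQ_{ij}$ it is consequently $\cD(\cL^i\otimes\omega_X^{j+1/2})$. Thus $Q$ lifts to a global section of
\[
\cD_{s,t}:=\cD(\cL^s\otimes\omega_X^t)\quad\text{for all }(s,t)\in\mathbb Z\times(\tfrac12+\mathbb Z).
\]

It remains to interpolate. Let $\cF_k$ be the sheaf on $X$ of invariant operators of order at most $k$ on $\widehat X$, twisted by $\omega_X^t$ with $t$ an indeterminate. Write $s$ for the Euler operator. The order along $X$ defines a filtration $\cF_k^j$ with
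\[
\cF_k^j/\cF_k^{j-1}=\aS^jT_X\otimes\C[t][s]_{\leq k-j}.
\]
We show by induction on $k$ that $Q$ lifts to $H^0(\cF_k)$; then we set $t=0$.

By induction, all global sections of the above quotients lift for $j<k$. So the maps $H^1(\cF_k^{j-1})\to H^1(\cF_k^j)$ are injective for $j<k$, and the same holds for the order filtration of every $\cD_{s,t}$. The obstruction to lifting $Q$ lies in $H^1(\cF_k^{k-1})$. If it is non-zero, it comes from $H^1(\cF_k^j)$ for a minimal $j$, and has non-zero image in $H^1(X,\aS^jT_X)[s,t]$. By the injectivity just noted, this polynomial vanishes at every $(s,t)$ for which $Q$ lifts to $\cD_{s,t}$. Those points are Zariski dense, a contradiction.
\end{proof}

\subsection{Proofs of Theorem \ref{t.cot} and Corollary \ref{c.simple}}

\begin{proof}[Proof of Theorem \ref{t.cot}]
Assume (1). Then (2) follows from Lemma \ref{l.gauss} and Theorem \ref{t.main}. Proposition \ref{p.lift} gives $\gr D(X)=S$, and hence the last assertion. If $P$ has order $k$ and symbol $Q$, then
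\[
k!\,Q(df_1,\dots,df_k)=[\dots[P,f_1],\dots,f_k](1).
\]
So all symmetric tensors are logarithmic along a valuation preserved by $D(X)$, and (3) follows from (2).

Now suppose that (1) fails. Take the valuations $v_j$ of Proposition \ref{p.seq} for $U=T^*X$, and their limit $v$. Let $w_j$ and $w$ be their restrictions to $K$. We show that $w$ violates both (2) and (3).

Let $\Pi$ be the Poisson tensor. For $Q\in S$ of degree $k$, the function $Q(df_1,\dots,df_k)$ is a constant multiple of $\{\dots\{Q,f_1\},\dots,f_k\}$. Hence $w_j^{\log}(Q)\geq v_j(Q)+k\,v_j^{\log}(\Pi)$, and so
\begin{equation}\label{e.wj}
\liminf_j\tilde w_j(Q)\geq0\quad\text{for all }Q\in S.
\end{equation}
In particular, all symmetric tensors are logarithmic along $w$.

Suppose that $w$ is trivial. Let $x_i$ be a transcendence basis of $K$, with dual fibre coordinates $\xi_i$. Since $v$ is Poisson and $v(x_i)=0$, the derivations $\partial/\partial\xi_i$ do not lower $v$. Differentiating the elements of $S$ of degree $k$ exactly $k-1$ times, we get linear forms on which $v\geq0$. These span $\bigoplus K\xi_i$, because $S$ generates the function field. Thus $v\geq0$ on $K[\xi]$, so $v$ has a centre on $T^*X$. This contradicts Lemma \ref{l.centre}. Hence $w$ is non-trivial, and (2) fails.

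Along the ultrafilter, the $w_j$ are therefore non-trivial. As restrictions of divisorial valuations, they are divisorial. Apply Lemma \ref{l.norm} to them. The numbers $\tilde w_j(h)$ and $\tilde w_j(y_i)$ are bounded below by \eqref{e.wj}. Each is bounded above by the value of $w_j$ on a fixed element of $K^\times$, hence by a constant. Using \eqref{e.wj} on a basis of $V_m$ and passing to the limit, we get
\[
0\leq m\bigl(w(Pf)-w(f)\bigr)+C,
\]
with $C$ independent of $m$. Thus $w(Pf)\geq w(f)$, and (3) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.simple}]
Suppose that a non-trivial valuation $w$ is preserved by $D(X)$. It is non-negative on $\C[X]$, and positive on some non-zero function. The ideals $\{w\geq c\}$ are $D(X)$-submodules, and each of them meets every non-zero submodule non-trivially. A simple submodule would lie in their intersection, which is zero. So Theorem \ref{t.cot} applies. Finally, $\C[X]$ is the degree zero part of $S$.
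\end{proof}

\section{Affine cones}

We now prove Theorem \ref{t.cone}. Put $n=\dim Z$, and let $\Gm$ act on the punctured cone $X$ by scalars. Let $e\in S(X)$ be the Euler field. The symmetric tensors of degree $k$ and weight $j$ on $X$ form $H^0(Z,\aS^k\cE\otimes\cO(j))$. Inside $T^*X/\Gm$ we have $T^*Z=\{e=0\}$ and $Z^\natural=\{e=1\}$.

\begin{lem}\label{l.vertex}
Suppose that $\cO_{\bP\cE}(1)$ is big. Let $w$ be a valuation of $\C(X)$ along which all symmetric tensors are logarithmic. If $w$ is trivial on $\C(Z)$, then it is trivial.
\end{lem}

\begin{proof}
Let $y$ be a non-zero linear coordinate, so that $\C(X)=\C(Z)(y)$ and $w(y)\geq0$. If $w$ is non-trivial, it is a multiple of the order along a monic irreducible $f\in\C(Z)[y]$. Since $e$ is logarithmic, $w(yf'/f)\geq0$, so $f=y$.

By bigness, there is a non-zero symmetric tensor of weight $-1$. Its values on $d\log y$ and the forms $d\log z$, $z\in\C(Z)^\times$, lie in $y^{-1}\C(Z)$ and are not all zero. It is therefore not logarithmic.
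\end{proof}

\begin{proof}[Proof of Theorem \ref{t.cone}]
For the first two implications, let $w$ be a valuation of $\C(X)$ along which all symmetric tensors are logarithmic. By Theorem \ref{t.cot} and Lemma \ref{l.vertex}, it suffices to show that $\cO_{\bP\cE}(1)$ is big and that $w$ is trivial on $\C(Z)$.

\smallskip\noindent(2)$\Rightarrow$(1).
By \eqref{e.FL} and Proposition \ref{p.lift}, the maps $H^0(\aS^k\cE)\to H^0(\aS^kT_Z)$ are surjective. Hence $h^0(\aS^k\cE)=\sum_{j\leq k}h^0(\aS^jT_Z)$ grows like $k^{2n}$, which gives bigness. Surjectivity also shows that all symmetric tensors on $Z$ are logarithmic along $w|_{\C(Z)}$. This restriction is trivial by Theorem \ref{t.cot} for $Z$.

\smallskip\noindent(3)$\Rightarrow$(1).
The divisor $\bP T_Z\in|\cO_{\bP\cE}(1)|$ has quasi-affine complement, so it is big. Suppose that $w|_{\C(Z)}$ is non-trivial, with centre $\zeta\in Z$. Choose coordinates $z_1,\dots,z_n$ near $\zeta$ with $w(z_1)>0$, and a linear form $y$ not vanishing at $\zeta$. Locally, $Z^\natural$ consists of the covectors $d\log y+\sum u_i\,dz_i$.

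Every function on $Z^\natural$ is the restriction of some $Q\in H^0(\aS^k\cE)$. Its coefficient of $u^\alpha$ is a constant times the value of $Q$ on $\alpha_i$ copies of each $dz_i$ and $k-|\alpha|$ copies of $d\log y$. This coefficient has valuation at least $\sum\alpha_iw(z_i)$, so it vanishes at $\zeta$ if $\alpha_1>0$. Thus all regular functions are independent of $u_1$ on the fibre over $\zeta$. This contradicts (3).

\smallskip\noindent(1)$\Rightarrow$(3).
The variety $M=\overline{T^*X}$ contains $T^*X$ as an open subset, and has a finite stratification by smooth symplectic Poisson subvarieties \cite[Theorem 2.3]{Kal}. The function $e$ is a moment map for the action of $\Gm$. Every fixed point is a critical point of $e$ on its stratum, so $e(M^{\Gm})$ is finite. This set is stable under scaling the cotangent fibres, so it is contained in $\{0\}$.

All orbits in $\{e=1\}\subset M$ are therefore one-dimensional, and hence closed. The affine quotient of $\{e=1\}$ is then geometric, and contains $Z^\natural$ as an open subset.

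\smallskip\noindent(1)$\Rightarrow$(2).
Let $M^{\rm ss}\subset M$ be the locus where some function of positive weight does not vanish. It has no fixed points, and contains $T^*X$ and $\{e\neq0\}$. The morphism $M^{\rm ss}/\Gm\to M/\!\!/\Gm$ is projective and is an isomorphism over $\{e\neq0\}$. Its target is normal, so its fibres are connected. Let $Y\to Y_0$ be its restriction over $\{e=0\}$. Then $T^*Z$ is open in $Y$.

The scheme $Y$ is covered by quotients of the slices $\Sigma_f=\{e=0,f=1\}\subset M$ by finite cyclic groups, where $f$ has weight $m>0$. Since $\{e,\log f\}=\pm m$, the Hamiltonian flows of $e$ and $\log f$ give a local analytic Poisson isomorphism $M\cong\Sigma_f\times\C^2$. So $\Sigma_f$ has symplectic singularities, and so does $Y$ by \cite[Proposition 2.4]{Bea}. The form restricts to the canonical one on $T^*Z$.

The affine scheme $Y_0$ is a cone, because $S(X)^{\Gm}$ is non-negatively graded with degree zero part $\C$. Hence $Y$ is connected, and thus irreducible. Both $Y$ and $Y_0$ have dimension $2n$, so $Y\to(Y_0)_{\rm red}$ is projective and birational. It follows that $T^*Z$ has birational affinization, and that every valuation non-negative on $S(Z)$ has a centre on $Y$. By Lemma \ref{l.centre} and Theorem \ref{t.main}, $\overline{T^*Z}$ is symplectic. Now (2) follows from \eqref{e.FL}.
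\end{proof}

\end{document}
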